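\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,amsfonts}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\rT}{\rho_{\mathrm T}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\title[A critical point for the attractive Tonks gas]{The liquid--vapour critical point of the Tonks gas with power-law attraction}
\author{Claude}
\date{Autonomous unpublished manuscript}

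\begin{document}

\begin{abstract}
We study hard rods of length $1$ in $\R$ that attract each other through the pair potential $-|x|^{-\alpha}$. For every fixed $\alpha>1$ close enough to $1$ we prove that this fluid has a liquid--vapour critical point. At and above a temperature $T_c$ the density is continuous in the activity. At every temperature below $T_c$ it jumps, along a continuous coexistence line that ends at the critical point. The critical exponents of the coexistence curve, the compressibility and the critical isotherm are $1/2$, $1$ and $3$, and the law of the rectilinear diameter holds. There is no Kac limit, no many-body force and no symmetry between the phases. The proof rests on an exact fixed point equation of van der Waals type and on an infrared bound obtained by rearranging configurations. \\

\noindent\emph{Keywords:} Liquid--vapour transition, critical exponents, hard rods, van der Waals equation, long-range interactions.
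\end{abstract}
\maketitle

\section{Introduction}

This article is about rods of length $1$ that move on the real line, cannot overlap, and attract each other with the pair potential $-|x|^{-\alpha}$. Without the attraction this is the \emph{Tonks gas}~\cite{tonks}, whose pressure at activity $z$ solves $p=ze^{-p}$. Jansen~\cite{jansen} used the analogous fixed point equation to show that mixtures of hard rods have an analytic pressure and a convergent virial series throughout their fluid domain, and that the only other regime is close packing. With the attraction, the model has the two ingredients from which van der Waals built his theory of liquids and vapours. We use it to answer three questions about that theory.

The first question is whether a continuum fluid with two-body forces has a critical point. Kac, Uhlenbeck and Hemmer~\cite{kuh} and Lebowitz and Penrose~\cite{lp} derived the van der Waals--Maxwell theory in the limit of an infinitely weak attraction of infinite range. For a fixed interaction, the known theorems give first-order transitions. Johansson~\cite{joh91,joh95} proved phase separation at low temperature for one-dimensional gases whose attraction decays with an exponent $1<\alpha<2$, the continuum counterpart of Dyson's theorem~\cite{dyson}. This is the closest earlier work. In higher dimensions there are results for the Widom--Rowlinson mixture~\cite{ruelle71}, for four-body Kac forces~\cite{lmp}, for a pair interaction tied to a grid of boxes~\cite{hjlp}, for saturated interactions~\cite{dr}, and for specially constructed radial pair potentials~\cite{openai}. Solvable one-dimensional fluids with many-body cluster forces were studied by Fisher and Felderhof~\cite{ff}. To our knowledge, no one-component continuum fluid with a fixed pair potential has been shown to have a coexistence line that ends at a critical point. Theorems~\ref{thm:diagram} and~\ref{thm:exponents} show this for the attractive rods when $\alpha$ is close to $1$.

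The second question concerns the behaviour near the critical point. Classical exponents are expected for slowly decaying forces. They are known for hierarchical models~\cite{bs} and for long-range Ising ferromagnets~\cite{af}. In the ferromagnet, spin-flip symmetry locates the coexistence line, and correlation inequalities and reflection positivity control its end point. In a fluid, the line itself has to be found. We prove that, with $t=\beta/\beta_c-1$, the densities of the coexisting vapour and liquid satisfy
\begin{equation}\label{eq:intro-curve}
 \rho_\pm=\rho_c\pm\sqrt{A_1t/A_2}+A_3t+O(t^{3/2})\qquad(t\searrow0),
\end{equation}
that the compressibility diverges like $1/|t|$ as $t\nearrow0$, and that the critical isotherm is cubic (Theorem~\ref{thm:exponents}). The term $A_3t$ reflects the asymmetry between the phases.

The third question is how much of the van der Waals equation survives when no limit is taken. In terms of the density $\rT(\mu)$ of the Tonks gas at activity $e^\mu$, that equation reads $\rho=\rT(\mu+b\rho)$, with $b$ proportional to the inverse temperature. We prove that
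\begin{equation}\label{eq:intro-fixed}
 \rho=r(\mu+b\rho)
\end{equation}
holds exactly, down to and including the critical temperature, with a temperature-dependent function $r$ that is close to $\rT$ together with five derivatives (Theorem~\ref{thm:fixed}). The leading singularities of the density therefore come from solving~\eqref{eq:intro-fixed}, just as in the classical theory.

The results are stated in Section~\ref{sec:results}. Section~\ref{sec:fixed} explains Eq.~\eqref{eq:intro-fixed} and introduces a sequence of gases with truncated attraction. Section~\ref{sec:infrared} compares the full gas with the truncated ones, Section~\ref{sec:truncated} determines their equations of state, and Section~\ref{sec:diagram} deduces the theorems.

\section{Model and results}\label{sec:results}

Let $\alpha=1+\sigma$ with $\sigma>0$. For a bounded interval $\Lambda$ set
\[
 \Xi_\Lambda=\sum_{N\ge0}\frac{z^N}{N!}\int_{\Lambda^N}\mathbf 1\bigl(\forall i\ne j:\ |x_i-x_j|\ge1\bigr)\exp\Bigl(\beta\sum_{i<j}|x_i-x_j|^{-\alpha}\Bigr)\dd x,
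\]
and let $p=\lim_{|\Lambda|\to\infty}|\Lambda|^{-1}\log\Xi_\Lambda$ be the pressure, in units of the temperature.

We write the potential as a mixture of kernels of finite range, in the manner of~\cite{fl}. Fix an even $C^\infty$ probability density $u$ supported in $[-\frac12,\frac12]$. Put $u_s(x)=s^{-1}u(x/s)$, $w_s=u_s*u_s$, and
\[
 J=\int_1^\infty w_s\,\nu(\dd s),\qquad \nu(\dd s)=\sigma s^{-1-\sigma}\dd s .
\]
Then $\int J=1$. For $|x|\ge1$ a change of variables gives $J(x)=\beta_0|x|^{-\alpha}$, where $\beta_0=\sigma\int_0^1y^\sigma w_1(y)\dd y$. Note that $\beta_0\le\sigma/2$ and $\beta_0/\sigma\to1/2$ as $\sigma\to0$. We use the parameters
\[
 b=\beta/\beta_0,\qquad \tau=\sqrt b,\qquad \mu=\log z-\tfrac12bJ(0).
\]
Let $\Omega$ be the set of subsets of $\R$ whose points have mutual distances at least $1$, viewed as counting measures. A finite $\omega\in\Omega$ has the weight
\begin{equation}\label{eq:weight}
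 \exp\Bigl(\mu\,\omega(\R)+\frac b2\langle\omega,J*\omega\rangle\Bigr).
\end{equation}
The pressure $p(\beta,\mu)$ is convex in $\mu$. Its left and right derivatives are denoted by $\rho_-(\beta,\mu)$ and $\rho_+(\beta,\mu)$, and by $\rho(\beta,\mu)$ when they agree.

\begin{theorem}\label{thm:diagram}
There is $\sigma_0>0$ such that for every $\sigma\in(0,\sigma_0)$ there are $\beta_c>0$, $\mu_c\in\R$ and $\rho_c\in(0,1)$ with the following properties.
\begin{enumerate}
\item[(a)] For $0<\beta\le\beta_c$ the function $p(\beta,\cdot)$ is continuously differentiable on $\R$. Moreover $\rho(\beta_c,\mu_c)=\rho_c$.
\item[(b)] For every $\beta>\beta_c$ there is a unique $\mu_*(\beta)$ such that
\[
 \rho_-(\beta,\mu_*(\beta))<\rho_c<\rho_+(\beta,\mu_*(\beta)).
\]
The function $\mu_*$ is continuous, and $\mu_*(\beta)\to\mu_c$ as $\beta\searrow\beta_c$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:exponents}
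Let $\sigma\in(0,\sigma_0)$ and $t=\beta/\beta_c-1$. There are $A_1,A_2,A_3>0$ such that:
\begin{enumerate}
\item[(a)] As $t\nearrow0$ along the line $\rho=\rho_c$, we have $\partial\rho/\partial\mu=(A_1|t|)^{-1}+O(1)$.
\item[(b)] At $t=0$, we have $\mu-\mu_c=A_2(\rho-\rho_c)^3+O((\rho-\rho_c)^4)$ as $\mu\to\mu_c$.
\item[(c)] As $t\searrow0$, the densities $\rho_\pm(\beta,\mu_*(\beta))$ satisfy~\eqref{eq:intro-curve}.
\end{enumerate}
As $\sigma\to0$ the constants tend to their van der Waals values,
\[
 \Bigl(\frac{\beta_c}{\sigma},\ \rho_c,\ p(\beta_c,\mu_c),\ A_1,\ A_2,\ A_3\Bigr)\to\Bigl(\frac{27}8,\ \frac13,\ \frac18,\ \frac{27}4,\ \frac{243}{16},\ \frac2{15}\Bigr).
\]
\end{theorem}

From $p=e^{\mu-p}$ one finds that the density $\rT$ of the Tonks gas has the inverse function
\[
 \mu_{\mathrm T}(\rho)=\log\frac\rho{1-\rho}+\frac\rho{1-\rho},\qquad\text{so that}\quad \rT'=\rT(1-\rT)^2 .
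\]

\begin{theorem}\label{thm:fixed}
Let $\sigma\in(0,\sigma_0)$ and $b_c=\beta_c/\beta_0$. There is a $C^5$ function $r(\tau,y)$ on $[0,\sqrt{b_c}]\times(-\infty,60)$ such that for $0<b\le b_c$ and $\mu\le50$ the density is the unique solution in $[0,1]$ of
\[
 \rho=r(\sqrt b,\ \mu+b\rho).
\]
The $C^5$ distance between $r$ and $(\tau,y)\mapsto\rT(y)$ tends to $0$ as $\sigma\to0$.
\end{theorem}

The number $50$ is a matter of convenience; $\mu_c$ is close to $-2.44$. All three theorems are proven in Section~\ref{sec:diagram}.

\begin{remark}
Our $\sigma_0$ is small and we do not compute it. The classical exponents are expected for all $\sigma<1/2$. We prove finite smoothness of $r$, not analyticity. For $\beta>\beta_c$ we do not exclude further jumps of the density away from $\mu_*(\beta)$.
\end{remark}

\section{A fixed point equation}\label{sec:fixed}

\subsection{Van der Waals theory}
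If the field $bJ*\omega$ felt by a rod is replaced with its mean $b\rho$, one obtains $\rho=\rT(\mu+b\rho)$. Equivalently $\mu=g_{\mathrm W}'(\rho)$, where
\[
 g_{\mathrm W}(\rho)=\rho\log\frac\rho{1-\rho}-\rho-\frac b2\rho^2,\qquad g_{\mathrm W}''(\rho)=\frac1{\rho(1-\rho)^2}-b .
\]
This function loses convexity at $b=27/4$, $\rho=1/3$. For small $\sigma$ most of the mass of $\nu$ sits on long scales, so the replacement changes the pressure only a little. But a small error in the pressure says nothing about the immediate vicinity of the critical point. We need to control the error together with its derivatives, at all scales.

\subsection{Truncated gases}\label{sec:scales}
Given constants $M,Q,K_0$, put
\[
 K_{k+1}=K_k^M,\qquad L_k=K_k^Q,\qquad a_k=L_k^{-\sigma},\qquad J_k=\int_1^{L_k}w_s\,\nu(\dd s).
\]
The \emph{gas of level $k$} has the weight~\eqref{eq:weight} with $J_k$ in place of $J$; let $p_k$ be its pressure. Its interaction has range $L_k$, and the omitted part has integral $a_k$. We shall write its equation of state as $\rho=r_k(\mu+b(1-a_k)\rho)$.

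At the critical point of the full gas, the gas of level $k$ is still supercritical, by a margin of order $a_k$. The field added in passing to level $k+1$ has fluctuations of order at most $L_k^{-1/2}$. For small $\sigma$ these are tiny compared with a high power of the next margin $a_{k+1}$. So the mean-field replacement is accurate at every step, and $r_{k+1}-r_k$ is small. As in Moser's iteration scheme~\cite{moser}, bounds on six derivatives are allowed to grow with $k$, and interpolation gives convergence of five.

The constants are chosen in the following order. Proposition~\ref{prop:infrared} provides a number $\theta\in(0,\frac14]$. Then $M\ge10$ is taken large, then $Q\ge20/\theta$ large, then $K_0$ large, and finally $\sigma\le\min\{\theta,(2MQ)^{-1}\}$ small. Constants $C,c>0$ may depend on $u,M,Q$, but never on $K_0$, $\sigma$, $k$, $b$ or $\mu$.

The hard core enters through the bounds
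\begin{equation}\label{eq:hardcore}
 0\le w_s*\omega\le1+C/s,\qquad |(w_s*\omega)'|\le C/s\qquad(\omega\in\Omega,\ s\ge1),
\end{equation}
which follow from $|f(x)|\le\int_x^{x+1}(|f|+|f'|)$. In particular $J*\omega\le2$ for small $\sigma$. Comparing with the pressure $p_{\mathrm T}$ of the Tonks gas, we get
\begin{equation}\label{eq:crude}
 p_{\mathrm T}\le p\le p_{\mathrm T}+b,\qquad p_{\mathrm T}\le p_0\le p_{\mathrm T}+Cb(1-a_0).
\end{equation}

\section{Density fluctuations in equilibrium states}\label{sec:infrared}

In this section $b>0$ and $\mu\in\R$ are arbitrary. Let $P$ be a translation invariant probability measure on $\Omega$, with density $\rho(P)$. Let $\ent_B(P)$ be the entropy $-\E\log(\dd P_B/\dd\lambda_B)$ of its restriction $P_B$ to $[0,B)$, relative to $\lambda_B=\sum_N\dd x_1\cdots\dd x_N/N!$. Put $Y_s=u_s*\omega$ and
\begin{gather*}
 \ent(P)=\lim_{B\to\infty}\ent_B(P)/B=\inf_{B>0}\ent_B(P)/B,\\
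 F(P,\mu)=\ent(P)+\mu\rho(P)+\frac b2\int_1^\infty\E\,Y_s(0)^2\,\nu(\dd s).
\end{gather*}
Define $F_k$ likewise, with the integral stopped at $L_k$. We use the variational principle for hard-core gases~\cite{gm,georgii,ruelle-book}: these functionals are affine and upper semicontinuous, and $p=\max_PF$, $p_k=\max_PF_k$. Maximizers of $F$ are called \emph{equilibrium states}. Both $\rho_-$ and $\rho_+$ are densities of ergodic equilibrium states.

The \emph{spectral measure} $S$ of $P$ is defined by $\E|\langle\omega,f\rangle|^2=\int|\hat f(\xi)|^2S(\dd\xi)$, where $\hat f(\xi)=\int e^{i\xi x}f(x)\dd x$; see~\cite[Chapter 8]{dv}. Taking $f(x)=e^{-i\xi_0x}u(x)$ and using the hard core shows that unit intervals have bounded $S$-measure. Hence
\begin{equation}\label{eq:Sbound}
 \int\min(1,\xi^{-2})\,S(\dd\xi)\le C .
\end{equation}
If $P$ is ergodic, then $S(\{0\})=\rho(P)^2$.

The next proposition replaces the infrared bound of~\cite{fss}. The idea is to cut a configuration into blocks and to sort the blocks by their number of rods. This costs little entropy, and it would gain energy if the density had large fluctuations of long wavelength.

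\begin{prop}\label{prop:infrared}
There is $\theta\in(0,\frac14]$, depending only on $u$, such that for $\sigma\le\theta$ every equilibrium state satisfies
\[
 \int_{0<|\xi|\le1/2}|\xi|^{-\theta}S(\dd\xi)\le C\Bigl(1+\frac{1+p}b\Bigr).
\]
\end{prop}

\begin{proof}
Let $\sigma\le\theta\le\frac14$. Until $\theta$ is fixed, constants depend only on $u$. Fix $B\ge2$, and let $N=\omega([0,B))$ and $\bar\omega=N/B$, so that $\bar\omega^2\le3$. For each $n$ with $q_n=P(N=n)>0$, fill the intervals $j(B+1)+[0,B)$, $j\in\Z$, with independent samples of $P_B(\,\cdot\mid N=n)$. The result lies in $\Omega$. Let $P^n$ be its law after a uniform random shift. Since $N$ takes at most $B+2$ values,
\[
 (B+1)\sum_nq_n\ent(P^n)\ge\ent_B(P)-\log(B+2)\ge B\ent(P)-\log(B+2).
\]
Also $(B+1)\sum_nq_n\rho(P^n)=B\rho(P)$. Put
\[
 U_s=B\,\E_PY_s(0)^2,\qquad U_s'=(B+1)\sum_nq_n\E_{P^n}Y_s(0)^2 .
\]
From $F(P^n,\mu)\le p=F(P,\mu)$ we obtain
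\begin{equation}\label{eq:sorting}
 \frac b2\int_1^\infty(U_s'-U_s)\,\nu(\dd s)\le p+\log(B+2).
\end{equation}

Let $\E'$ refer to the new configuration before the shift, averaged over $n$. By periodicity, $\int_0^{B+1}Y_s$ has mean $n$ for each $n$. Therefore
\begin{equation}\label{eq:new}
 U_s'=\E'\int_0^{B+1}(Y_s-\bar\omega)^2\dd x+(B-1)\E_P\bar\omega^2 .
\end{equation}
Let $\kappa(\xi)=\sin^2(B\xi/2)/(B\xi/2)^2$, so that $\E_P\bar\omega^2=\int\kappa\,\dd S$. For $s>B$ we drop the first term in~\eqref{eq:new} and get
\[
 U_s'-U_s\ge B\int\bigl(\kappa(\xi)-\hat u(s\xi)^2\bigr)S(\dd\xi)-3 .
\]
For $s\le B$ we note that $\E_P[\bar\omega\int_0^BY_s]=B\int\kappa(\xi)\hat u(s\xi)S(\dd\xi)\le B\E_P\bar\omega^2$. Hence $U_s\le\E_P\int_0^B(Y_s-\bar\omega)^2+B\E_P\bar\omega^2$. For $x\in(s/2,B-s/2)$ the pair $(Y_s(x),\bar\omega)$ has the same law in the old and the new configuration. For the remaining $x\in[0,B]$, a set of length $s$, we use
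\[
 \Bigl|\hat u(s\xi)e^{i\xi x}-\frac1B\int_0^Be^{i\xi y}\dd y\Bigr|^2\le C\gamma_s(\xi),\qquad \gamma_s(\xi)=\min\{(B\xi)^2,1,(s\xi)^{-2}\}.
\]
Thus $U_s'-U_s\ge-Cs\int\gamma_s\,\dd S-3$. Inserting both bounds into~\eqref{eq:sorting} gives
\begin{equation}\label{eq:Phi}
 \int\Phi_B\,\dd S\le\frac1B\Bigl(3+\frac{2p+2\log(B+2)}b\Bigr),
\end{equation}
where
\[
 \Phi_B(\xi)=\int_B^\infty\bigl(\kappa(\xi)-\hat u(s\xi)^2\bigr)\nu(\dd s)-C\int_1^B\frac sB\,\gamma_s(\xi)\,\nu(\dd s).
\]

We have $\Phi_B(0)=0$. For $\xi\ne0$ let $\lambda=1/|\xi|$, and put $c_0=\inf_{|y|\ge1}(1-\hat u(y)^2)>0$. Using $\nu([s,\infty))=s^{-\sigma}$, $\kappa\ge\max\{0,1-(B\xi)^2\}$ and $|\hat u(y)|\le C/|y|$, we find
\[
 B^\sigma\Phi_B(\xi)\ge\begin{cases}
 c_0(B/\lambda)^\sigma-C(B/\lambda)^2,& B\le\lambda,\\
 -C(\lambda/B)^{3/4},&2\le\lambda<B,\\
 -C\lambda^2B^{-3/4},&\lambda<2.
 \end{cases}
\]
Multiply~\eqref{eq:Phi} by $B^{\sigma+\theta-1}$ and integrate over $B\in[2,B_1]$. The right-hand side is at most $C(1+(1+p)/b)$. On the left, frequencies with $\lambda<2$ contribute at least $-C$, by~\eqref{eq:Sbound}. For $\lambda\ge2$ and $\lambda_1=\min(\lambda,B_1)$,
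\[
 \int_2^{B_1}B^{\sigma+\theta-1}\Phi_B(\xi)\,\dd B\ge\Bigl(\frac{c_0}{2\theta}-C_1\Bigr)\Bigl(\frac{\lambda_1}\lambda\Bigr)^\sigma\lambda_1^\theta-\frac{2c_0}\theta,
\]
with $C_1$ depending only on $u$. Fix $\theta$ so that $c_0/(2\theta)\ge C_1+1$. Use~\eqref{eq:Sbound} once more and let $B_1\to\infty$.
\end{proof}

For $\rho\in[0,1]$ define
\[
 f_k(\rho)=\sup_\mu\bigl(\mu\rho-p_k(\mu)\bigr),\qquad g_k(\rho)=f_k(\rho)-\tfrac12ba_k\rho^2 .
\]
Thus $g_k$ is the free energy obtained by treating the scales beyond $L_k$ as a mean field.

\begin{corollary}\label{cor:compare}
Let $\rho$ be $\rho_-(\beta,\mu)$ or $\rho_+(\beta,\mu)$, and let $\mu'=\mu+ba_k\rho$. With $\eps_k=C(1+b+p)K_k^{-20}$, we have for every $k$
\begin{align}
 s\rho&\le p_k(\mu'+s)-p_k(\mu')+\eps_k&&(s\in\R),\label{eq:tangent}\\
 g_k(\rho)-\mu\rho-\eps_k&\le-p\le g_k(\rho')-\mu\rho'&&(\rho'\in[0,1]).\label{eq:minimizer}
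\end{align}
\end{corollary}

\begin{proof}
Let $P$ be an ergodic equilibrium state of density $\rho$. Proposition~\ref{prop:infrared} and~\eqref{eq:Sbound} give
\[
 b\Var Y_s(0)=b\int_{\xi\ne0}\hat u(s\xi)^2S(\dd\xi)\le C(1+b+p)s^{-\theta}.
\]
Since $L_k^{-\theta}\le K_k^{-20}$, it follows that
\begin{equation}\label{eq:upper}
 p\le F_k(P,\mu)+\tfrac12ba_k\rho^2+\eps_k=F_k(P,\mu')-\tfrac12ba_k\rho^2+\eps_k .
\end{equation}
Every translation invariant $P'$ satisfies $\E_{P'}Y_s(0)^2\ge2\rho'\rho(P')-\rho'^2$. Maximizing over $P'$ yields
\begin{equation}\label{eq:lower}
 p\ge p_k(\mu+ba_k\rho')-\tfrac12ba_k\rho'^2\ge\mu\rho'-g_k(\rho').
\end{equation}
Now~\eqref{eq:minimizer} follows from $F_k(P,\mu)\le\mu\rho-f_k(\rho)$. Taking $\rho'=\rho$ in~\eqref{eq:lower} and comparing with~\eqref{eq:upper} gives $F_k(P,\mu')\ge p_k(\mu')-\eps_k$. Together with $F_k(P,\mu')+s\rho\le p_k(\mu'+s)$, this is~\eqref{eq:tangent}.
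\end{proof}

\section{Equation of state of the truncated gases}\label{sec:truncated}

In this section $0\le b\le10$. The induction requires a chemical potential that varies slowly in space. Put
\begin{gather*}
 H_k=60+20a_k+1/K_k,\qquad \|g\|_k=\|g\|_\infty+L_k^{1/2}\Lip g,\\
 \cH_k=\{h:\R\to\R\mid\sup h<H_k,\ \Lip h<L_k^{-1/2}\}.
\end{gather*}
The set $\cH_k$ is convex. Let $\cH_k^+$ be its $1/K_k$-neighbourhood in the norm $\|\cdot\|_k$. The Gibbs measure of level $k$ in an interval $\Lambda$, with field $h$ and boundary condition $\eta\subset\Lambda^c$, has the weight
\[
 \mathbf 1(\omega\cup\eta\in\Omega)\exp\Bigl(\langle\omega,h+bJ_k*\eta\rangle+\frac b2\langle\omega,J_k*\omega\rangle\Bigr).
\]
Its one-particle density at $x\in\Lambda$ is
\begin{equation}\label{eq:insertion}
 \rho_{k,\Lambda}^\eta[h](x)=\E\Bigl[\mathbf 1\bigl(\dist(x,\omega\cup\eta)\ge1\bigr)\,e^{h(x)+bJ_k*(\omega+\eta)(x)+bJ_k(0)/2}\Bigr].
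\end{equation}
For $h\in\cH_k^+$ this is the mean of a local observable bounded by $C$.

For a quantity of level $k$, the symbol $D^j$ stands for any derivative of order $j$ with respect to $\tau$ and $h$, where $h$ is varied in directions $g$ with $\|g\|_k\le1$. Derivatives with respect to $h$ alone are written $D_h$. We use the elementary interpolation inequality
\begin{equation}\label{eq:interpolation}
 |D^jG|\le C\bigl(\delta^{-j}\sup|G|+\delta^{n-j}\sup|D^nG|\bigr)\qquad(j<n\le7,\ \delta\le1).
\end{equation}
The suprema run over a $\delta$-neighbourhood of the point in question, which may be one-sided in $\tau$. The inequality follows by comparing $G$ with its Taylor polynomial.

\subsection{The inductive statement}
We use a one-dimensional finite-size condition in the spirit of~\cite{ds}. Say that the gas of level $k$ with field $h$ \emph{mixes on the length} $\ell_*\ge L_k$ if, in every interval of length $3\ell_*$, any two boundary conditions induce laws on the middle third that are within total variation distance $1/2$.

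\begin{lemma}\label{lem:mixing}
Suppose that the gas mixes on the length $\ell_*$ for all $\tau$ in an interval and all $h$ in an open subset of $\cH_k^+$.
\begin{enumerate}
\item[(a)] In any interval, a change of the boundary condition on one side changes the law of the configuration at distance at least $s$ from that side by at most $2^{1-s/(3\ell_*)}$ in total variation.
\item[(b)] There is a unique Gibbs measure on $\R$. Its density $\rho_k[h]$ is smooth in $(\tau,h)$, and $\|D^j\rho_k[h]\|_\infty\le C_j\ell_*^j$. For a constant field, $\rho_k[\mu]=\partial_\mu p_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose that the change is on the left. Consider the leftmost window of length $3\ell_*$. On it, both measures are mixtures of Gibbs measures of the window. So we can sample both configurations up to the right end of its middle third in such a way that they agree on that third with probability at least $1/2$. If they agree, the conditional laws further to the right coincide, because the interaction has range at most $\ell_*$. Otherwise we repeat the procedure in the remaining interval. There is room for $\lfloor s/(3\ell_*)\rfloor$ attempts.

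(b) Uniqueness and the formula for constant fields follow from (a) and~\eqref{eq:insertion}. Derivatives of the exponent in the Gibbs weight are sums, over unit cells, of bounded observables that depend only on rods within distance $L_k$ of the cell. Hence $D^j\rho_{k,\Lambda}^\eta[h](x)$ is a sum of joint cumulants of one observable at $x$ with at most $j$ cell observables. If the farthest cell is at distance $s\ge C_j\ell_*$ from $x$, a gap of length $c_js$ splits the observables into two groups. By (a), moments factorize across the gap up to an error $C_j2^{-c_js/(3\ell_*)}$, which therefore also bounds the cumulant. Summing gives $C_j\ell_*^j$, uniformly in $\Lambda$. These bounds pass to the limit $\Lambda\nearrow\R$.
\end{proof}

By (a), the law in a region is also insensitive to changes of the field far from it. We refer to both properties as \emph{locality}.

Suppose that Lemma~\ref{lem:mixing} applies for $b\le b_k$ and $h\in\cH_k$. For $\mu<H_k$ put $R_k(\mu)=\rho_k[\mu]$; we mostly suppress the argument $\tau$. The map $\mu\mapsto\mu+b(1-a_k)R_k(\mu)$ has derivative at least $1$. So we can define $r_k$ by
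\begin{equation}\label{eq:rk}
 R_k(\mu)=r_k\bigl(\mu+b(1-a_k)R_k(\mu)\bigr).
\end{equation}
The domain $\cY_k$ of $r_k$ contains $[0,\sqrt{b_k}]\times(-\infty,H_k)$. Set
\[
 \chi_k=\sup_{\mu<H_k}R_k'(\mu),\qquad m_k(b)=\frac1{\sup_yr_k'(y)}-b .
\]
Differentiating~\eqref{eq:rk} gives
\begin{equation}\label{eq:chi}
 1/\chi_k=m_k(b)+ba_k .
\end{equation}

\begin{prop}\label{prop:induction}
There are numbers $10=b_0>b_1>\dots>6$, with $m_k(b_{k+1})=-1/K_k$, such that for all $k\ge0$, $b\in[0,b_k]$ and $h\in\cH_k$:
\begin{enumerate}
\item[(H1)] the gas of level $k$ mixes on the length $L_k^2$;
\item[(H2)] $\|D^j\rho_k[h]\|_\infty\le K_k$ for $j\le6$;
\item[(H3)] $\|D_h\rho_k[h]g\|_\infty\le(\chi_k+K_k^{-2})\|g\|_k$;
\item[(H4)] $\|r_k-r_{k-1}\|_{C^5(\cY_k)}\le K_k^{-20}$, where $r_{-1}=\rT$, and $\cY_k\subset\cY_{k-1}$ if $k\ge1$.
\end{enumerate}
\end{prop}

It is essential that (H3) involves the true susceptibility $\chi_k$, with an error that tends to zero. Errors made at earlier levels are absorbed into $r_k$ and do not accumulate in (H3).

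We first record what (H4) at the levels $0,\dots,k$ implies. It gives $\|r_k-\rT\|_{C^5(\cY_k)}\le2K_0^{-20}$. Let $I=[\frac15,\frac12]$. We have $\rho(1-\rho)^2\le0.128$ on $[0,1]\setminus I$, and $\mu_{\mathrm T}'''\ge40$ on $I$. Hence, for large $K_0$:
\begin{enumerate}
\item[(P1)] $r_k'\le2/15$ wherever $r_k\notin I$.
\item[(P2)] On $I$ the inverse $r_k^{-1}$ exists. As a function of $(\tau,\rho)$ it is within $CK_0^{-20}$ of $\mu_{\mathrm T}$ in $C^5$. In particular $\partial_\rho^3r_k^{-1}\ge24$.
\item[(P3)] $m_k(b)=\min_I\partial_\rho r_k^{-1}-b=\frac{27}4-b+O(K_0^{-20})$. On $[6,b_k]$ the difference quotients of $m_k$ lie in $[-2,-\frac12]$. Also $|m_k-m_{k-1}|\le CK_k^{-20}$ if $k\ge1$.
\end{enumerate}

\subsection{Start of the induction}
Consider rods without attraction in a field $h\in\cH_0^+$, so that $h\le82$. Given everything outside it, a half-open unit interval is empty with probability at least $(1+e^{82})^{-1}$, and an empty unit interval decouples its two sides. The proof of Lemma~\ref{lem:mixing} therefore applies with a length that does not depend on $K_0$. So the density $\rT[h]$ of this gas has derivatives of order at most $7$ bounded by $C$, even with respect to the supremum norm of the directions. By locality we may freeze $h$ outside $[x-L_0^{1/4},x+L_0^{1/4}]$, and we find
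\[
 |\rT[h](x)-\rT(h(x))|\le CL_0^{-1/4}.
\]
For $h\in\cH_0$ and $\|g\|_0\le1$, a difference quotient with step $K_0^{-4}$ now gives $\|D_h\rT[h]g\|_\infty\le\frac4{27}+CK_0^{-4}$, provided that $Q\ge32$.

Fix a large $K_0$ and let $\sigma\to0$. Then $J_0\to0$ uniformly and $a_0\to1$. In intervals of length $3L_0^2$ the Gibbs measures and densities of level $0$ converge to those without attraction, uniformly in $b$, $h$ and $\eta$. So for small $\sigma$, (H1) holds on $\cH_0^+$, and $\|\rho_0[h]-\rT[h]\|_\infty\le e^{-L_0}$. By Lemma~\ref{lem:mixing}(b) and~\eqref{eq:interpolation}, the derivatives of this difference up to order $6$ are $O(e^{-cL_0})$ on $\cH_0$. In particular $\chi_0=\frac4{27}+O(e^{-cL_0})$. Properties (H2)--(H4) follow.

\subsection{The inductive step}
Assume (H1)--(H4) up to level $k$. By (P3), $m_k(6)>0$ and $m_k(b_k)<-1/K_k$; for $k\ge1$ this uses $m_{k-1}(b_k)=-1/K_{k-1}$. So there is a unique $b_{k+1}\in(6,b_k)$ with $m_k(b_{k+1})=-1/K_k$. From now on $b\le b_{k+1}$. Abbreviate
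\[
 K=K_k,\quad K'=K_{k+1},\quad \ell=L_k,\quad L=L_{k+1},\quad a=b(a_k-a_{k+1}).
\]
Let $\cJ$ denote the kernel $b(J_{k+1}-J_k)$ and also convolution with it. The kernel is non-negative and positive definite, and has range $L$ and integral $a$. A quantity is \emph{negligible} if it is bounded by $C_n\ell^{-n}$ for every $n$. Locality at level $k$ gives negligible errors at distances $\ell^3$ or more.

\smallskip
\emph{Step 1: a contraction.} By~\eqref{eq:chi},
\[
 1-a\chi_k=\frac{m_k+ba_{k+1}}{m_k+ba_k}.
\]
The denominator is at most $7$. The numerator is at least $1/2$ if $b\le6$. Otherwise it is at least $6K^{-1/2}-K^{-1}$, since $a_{k+1}=K^{-MQ\sigma}\ge K^{-1/2}$. Hence
\begin{equation}\label{eq:margin}
 a\chi_k\le1-\frac4K,\qquad \tilde\chi:=\frac{\chi_k}{1-a\chi_k}\le K^2 .
\end{equation}
For bounded $\psi$ we have $\|\cJ\psi\|_k\le(a+C\ell^{-1/2})\|\psi\|_\infty$. Together with (H3) this gives
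\begin{equation}\label{eq:contraction}
 \|D_h\rho_k[h]\cJ\psi\|_\infty\le(1-2/K)\|\psi\|_\infty\qquad(h\in\cH_k).
\end{equation}
By~\eqref{eq:hardcore} and the definition of $H_k$, we also have
\begin{equation}\label{eq:class}
 h+X+\cJ\psi\in\cH_k
\end{equation}
whenever $h\in\cH_{k+1}^+$, $\|X\|_k\le C\ell^{-1/3}$, and $\psi$ is the mean of a random element of $\Omega$. Indeed, the supremum of this field is at most $H_k-1/(2K)$ and its Lipschitz constant is at most $C\ell^{-5/6}$.

\smallskip
\emph{Step 2: an auxiliary field.} We linearize the attraction by a Gaussian field, as in~\cite{kuh}. We then study this field through its Langevin dynamics, a device familiar from convex lattice models~\cite{hs,fs}.

Fix $h\in\cH_{k+1}^+$, an interval $\Lambda$ of length $3L^2$, and a boundary condition $\eta$. Let $\Gamma$ be a centred Gaussian field with covariance $\cJ$. Let $\omega$ be an independent sample of the gas of level $k+1$ in $\Lambda$, and put $\phi=\Gamma+\cJ\omega$. By the Cameron--Martin formula, $\omega$ given $\phi$ is the gas of level $k$ with field $h+\cJ\eta+\phi$. The law of $\phi$ is that of $\Gamma$, weighted by the corresponding partition function. This law, restricted to $\Lambda$, is invariant for
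\begin{equation}\label{eq:langevin}
 \dd\phi=\bigl(-\phi+\cJ\rho_{k,\Lambda}^\eta[h+\cJ\eta+\phi]\bigr)\dd t+\sqrt2\,\tau\,\dd W,
\end{equation}
where $W$ is a Wiener process with spatial covariance $J_{k+1}-J_k$, and the density is extended by zero outside $\Lambda$. For a covariance of finite rank this is the usual statement about gradient diffusions. The general case follows by truncating the Mercer expansion on $\bar\Lambda$: the kernels and the Gaussian fields converge uniformly, and the nonlinear drift is bounded and globally Lipschitz on $C(\bar\Lambda)$, because $\Lambda$ holds boundedly many rods.

Let $\zeta_\Lambda$ be the piecewise linear function that equals $1$ on $\Lambda$ and vanishes at distance $L$ or more from it. Put
\[
 X^1(t)=\sqrt2\,\zeta_\Lambda\int_0^te^{s-t}\dd W(s),\qquad X=\tau X^1,\qquad \mathcal G=\Bigl\{\sup_{t\le\ell}\|X^1(t)\|_k\le\ell^{-1/3}\Bigr\}.
\]
The event $\mathcal G$ does not depend on $\tau$, $h$ or $\eta$. The derivative of order $j$ of $J_{k+1}-J_k$ is $O(\ell^{-1-j})$. So, after dividing space by $\ell$ and multiplying the stochastic integral by $\ell^{1/2}$, we have a Gaussian field which, along with its spatial derivative, has bounded variance and is uniformly H\"older in mean square. By Dudley's bound and the Borell--TIS inequality~\cite{at}, applied to polynomially many unit squares, $\mathcal G^c$ has negligible probability. So does the event $\|\zeta_\Lambda\Gamma\|_k>\ell^{-1/3}$. We work outside these two events.

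Start~\eqref{eq:langevin} from $\phi(0)=\zeta_\Lambda\Gamma+\cJ\omega$, so that it is stationary on $\Lambda$. The total field at time $t$ is the restriction to $\Lambda$ of
\begin{gather*}
 h^\Lambda(t)=h+\cJ\eta+e^{-t}\phi(0)+X(t)+\cJ\psi^\Lambda(t),\\
 \psi^\Lambda(t)=\int_0^te^{s-t}\rho_{k,\Lambda}^\eta[h^\Lambda(s)]\,\dd s .
\end{gather*}
We compare it with the solution of an equation that uses the same noise but involves neither $\eta$ nor $\phi(0)$:
\begin{equation}\label{eq:ode}
 h^\infty(t)=h+X(t)+\cJ\psi(t),\qquad \psi(t)=\int_0^te^{s-t}\rho_k[h^\infty(s)]\,\dd s .
\end{equation}
This is an ordinary differential equation for $\psi$ in $L^\infty(\R)$. Both $\psi(t)$ and $\eta+e^{-t}\omega+\psi^\Lambda(t)$ are means of random elements of $\Omega$. By~\eqref{eq:class}, the solution exists for $t\le\ell$, and $h^\Lambda(t)$ and $h^\infty(t)$ lie in $\cH_k$.

\smallskip
\emph{Step 3: proof of} (H1). Let $\Lambda_j$ be the set of points of $\Lambda$ at distance at least $4jL$ from $\Lambda^c$. Put $d_j(t)=\sup_{\Lambda_j}|\psi^\Lambda(t)-\psi(t)|$, so that $d_0\le C$. For $x\in\Lambda_{j+1}$ let $\zeta$ be piecewise linear, equal to $1$ on $[x-L,x+L]$ and zero outside $[x-2L,x+2L]$. Put $g=\zeta(h^\Lambda-h^\infty)$. Then $h^\infty+g\in\cH_k$. Since $\zeta\cJ\eta=0$,
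\[
 \|g\|_k\le(a+C\ell^{-1/2})d_j(t)+Ce^{-t}.
\]
By locality, $\rho_{k,\Lambda}^\eta[h^\Lambda](x)$ differs from $\rho_k[h^\infty+g](x)$ by at most a negligible $\eps$. So (H3) and~\eqref{eq:margin} give
\[
 d_{j+1}(t)\le\int_0^te^{s-t}\Bigl((1-2/K)d_j(s)+CKe^{-s}+\eps\Bigr)\dd s .
\]
By induction on $j$,
\[
 d_j(t)\le C(1-2/K)^j+CK^2e^{-t/K}+K\eps .
\]
This is negligible for $t=\ell$ and $j\ge L/8$. Hence $h^\Lambda(\ell)-h^\infty(\ell)$ is negligible on the $L$-neighbourhood $\Lambda'$ of the middle third of $\Lambda$.

By stationarity, the gas of level $k+1$ in $\Lambda$ is the average of the gases of level $k$ with field $h^\Lambda(\ell)$. Using locality, we may replace $\Lambda$ by $\Lambda'$ with empty boundary condition, then $h^\Lambda(\ell)$ by $h^\infty(\ell)$, and then $\Lambda'$ by $\R$. Each replacement changes the law on the middle third negligibly, and the final law does not depend on $\eta$. This proves (H1) at level $k+1$, for all $h\in\cH_{k+1}^+$.

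The same replacements apply to the density. The two discarded events contribute negligibly, by~\eqref{eq:insertion} and the Cauchy--Schwarz inequality. Averaging over $\eta$ in the infinite-volume measure, we obtain for the midpoint $x$ of $\Lambda$
\begin{equation}\label{eq:representation}
 \rho_{k+1}[h](x)=\E\bigl[\mathbf 1_{\mathcal G}\,\rho_k[h^\infty(\ell)](x)\bigr]+\text{negligible},
\end{equation}
uniformly in $x$, $b\le b_{k+1}$ and $h\in\cH_{k+1}^+$.

\smallskip
\emph{Step 4: proof of} (H2). Fix the noise in $\mathcal G$ and differentiate~\eqref{eq:ode} with respect to $(\tau,h)$; note that $\|g\|_k\le\|g\|_{k+1}$. A derivative $\psi_j=D^j\psi$ solves
\[
 \partial_t\psi_j=-\psi_j+D_h\rho_k[h^\infty]\cJ\psi_j+E_j,\qquad \psi_j(0)=0 .
\]
For $j\le6$, the chain rule and (H2) bound $\|E_j\|_\infty$ by $CK$ times a fixed polynomial in the norms of the derivatives of $\psi$ of lower order. By~\eqref{eq:contraction}, $\sup_t\|\psi_j\|_\infty\le K\sup_t\|E_j\|_\infty$. So the expectation in~\eqref{eq:representation} has derivatives of order at most $6$ bounded by $CK^{n_0}$, where $n_0$ is an absolute constant. We fix $M\ge n_0+1$.

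The same argument, with Lemma~\ref{lem:mixing}(b) in place of (H2), bounds the seventh derivatives of that expectation by a power of $\ell$. By Step 3 and Lemma~\ref{lem:mixing}(b), the seventh derivatives of $\rho_{k+1}$ are $O(L^{14})$. Hence~\eqref{eq:interpolation} shows that the error in~\eqref{eq:representation} has negligible derivatives up to order $6$, on the $K'^{-2}$-neighbourhood of $\cH_{k+1}$. This proves (H2) at level $k+1$, on that whole neighbourhood.

\smallskip
\emph{Step 5: the mean-field replacement.} For $h\in\cH_{k+1}^+$ let $v=v[h]:\R\to[0,1]$ solve
\[
 v(x)=R_k\bigl(h(x)+\cJ v(x)\bigr).
\]
By~\eqref{eq:margin} there is a unique solution, and
\begin{equation}\label{eq:vlip}
 \|v[h]-v[h']\|_\infty\le\tilde\chi\|h-h'\|_\infty .
\end{equation}
Applying this to translates of $h$ shows that $\bar h=h+\cJ v$ has Lipschitz constant at most $CK^2L^{-1/2}$. Freeze $\bar h$ outside $[x-\ell^3,x+\ell^3]$ and compare it with the constant field $\bar h(x)$. Locality and (H2) give
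\[
 |\rho_k[\bar h](x)-v(x)|\le CK^3\ell^3L^{-1/2}+\text{negligible}\le\ell^{-1}.
\]
On $\mathcal G$, it follows from~\eqref{eq:contraction} and~\eqref{eq:ode} that
\[
 \|\rho_k[h^\infty(t)]-v\|_\infty\le(1-2/K)\|\psi(t)-v\|_\infty+CK\ell^{-1/3}.
\]
By Gronwall's lemma, $\|\psi(\ell)-v\|_\infty\le e^{-2\ell/K}+CK^2\ell^{-1/3}$. For large $Q$, Eq.~\eqref{eq:representation} now yields
\begin{equation}\label{eq:meanfield}
 \|\rho_{k+1}[h]-v[h]\|_\infty\le\ell^{-1/4}\qquad(h\in\cH_{k+1}^+).
\end{equation}

\smallskip
\emph{Step 6: proof of} (H4). For $\mu<H_{k+1}$ put
\[
 \Delta(\tau,\mu)=R_{k+1}(\mu)-R_k\bigl(\mu+aR_{k+1}(\mu)\bigr).
\]
For a constant field $v$ is constant, so~\eqref{eq:meanfield} gives $|\Delta|\le2\ell^{-1/4}$. Below, $n_1,n_2$ are absolute constants. By (H2), $\|\Delta\|_{C^6}\le K'^{n_1}$. By~\eqref{eq:interpolation} with $\delta=\ell^{-1/24}$, we get $\|\Delta\|_{C^5}\le CK'^{n_1}\ell^{-1/24}$.

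Let $\rho=R_{k+1}(\mu)$ and $y=\mu+b(1-a_{k+1})\rho$. Evaluating~\eqref{eq:rk} at $\mu+a\rho$ gives the identity
\[
 r_{k+1}(y)=r_k\bigl(y-b(1-a_k)\Delta\bigr)+\Delta .
\]
Since $\mu+a\rho<H_k-1/(2K)$ and $10|\Delta|<1/(2K)$, the point $(\tau,y)$ lies in $\cY_k$. Since $\partial y/\partial\mu\ge1$, the derivatives up to order $6$ of $\mu$ as a function of $(\tau,y)$ are bounded by an absolute power of $K'$. The same holds for $r_k$. Therefore
\[
 \|r_{k+1}-r_k\|_{C^5(\cY_{k+1})}\le K'^{n_2}\ell^{-1/24}.
\]
This is at most $K'^{-20}$ if $Q\ge24M(n_2+20)$.

\smallskip
\emph{Step 7: proof of} (H3). By~\eqref{eq:chi}, $1/\tilde\chi=m_k+ba_{k+1}$ and $1/\chi_{k+1}=m_{k+1}+ba_{k+1}$. Both $\tilde\chi$ and $\chi_{k+1}$ are at most $K'$. So (P3) gives $|\tilde\chi-\chi_{k+1}|\le CK'^{-18}$. Let $h\in\cH_{k+1}$, $\|g\|_{k+1}=1$ and $s=K'^{-4}$. Comparing the fields $h+sg$ and $h$ by means of Step 4, \eqref{eq:vlip} and~\eqref{eq:meanfield}, we find
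\[
 \|D_h\rho_{k+1}[h]g\|_\infty\le\tilde\chi+2\ell^{-1/4}/s+K's\le\chi_{k+1}+K'^{-2}.
\]
This completes the proof of Proposition~\ref{prop:induction}. \qed

\section{Computation of the phase diagram}\label{sec:diagram}

Put $b_c=\lim b_k$. By (H4), $r_k$ converges in $C^5$ on $[0,\sqrt{b_c}]\times(-\infty,60)$ to a function $r$, and
\begin{equation}\label{eq:limit}
 \|r-r_k\|_{C^5}\le2K_{k+1}^{-20},\qquad \|r-\rT\|_{C^5}\le2K_0^{-20}.
\end{equation}
Properties (P1) and (P2) hold for $r$. The limit $m=\lim m_k$ equals $1/\sup r'-b$. By (P3) it vanishes at $b_c$ and is positive for $b<b_c$. Moreover $b_c=\frac{27}4+O(K_0^{-20})$. From $m_k(b_{k+1})=-1/K_k$ and~\eqref{eq:limit} we obtain
\begin{equation}\label{eq:gap}
 b_{k+1}-b_c\ge1/(3K_k).
\end{equation}

For $\rho\in I$ and $6\le b\le b_c$ put $\Psi(b,\rho)=r^{-1}(\sqrt b,\rho)-b\rho$. The function $\partial_\rho\Psi(b_c,\cdot)$ is strictly convex. Its minimum is $m(b_c)=0$, attained at a point $\rho_c$ close to $1/3$. Thus $\partial_\rho\Psi=\partial_\rho^2\Psi=0$ at $(b_c,\rho_c)$. Evaluating at this point, define
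\begin{gather*}
 \mu_c=\Psi,\qquad A_1=-b_c\partial_b\partial_\rho\Psi,\qquad A_2=\tfrac16\partial_\rho^3\Psi,\\
 B_1=\tfrac12b_c\partial_b\partial_\rho^2\Psi,\qquad B_2=\tfrac1{24}\partial_\rho^4\Psi,\qquad A_3=-\frac{B_1}{3A_2}-\frac{2A_1B_2}{5A_2^2}.
\end{gather*}
For $r=\rT$ one computes $(A_1,A_2,B_1,B_2,A_3)=(\frac{27}4,\frac{243}{16},0,-\frac{729}{64},\frac2{15})$. The actual values differ from these by $O(K_0^{-20})$.

\subsection{At and above the critical temperature}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Let $0<b\le b_c$ and $\mu\le50$. Let $\rho$ be $\rho_-$ or $\rho_+$. Taking $s=\pm K_k^{-2}$ in~\eqref{eq:tangent} and using (H2), we find $R_k(\mu+ba_k\rho)\to\rho$ as $k\to\infty$. Passing to the limit in~\eqref{eq:rk} gives $\rho=r(\mu+b\rho)$. The map $\rho\mapsto\rho-r(\mu+b\rho)$ is strictly increasing, because $br'\le1$ with equality at no more than one point. So the solution is unique and $\rho_-=\rho_+$. The last assertion follows from~\eqref{eq:limit}, since $K_0$ can be taken arbitrarily large when $\sigma$ is small.
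\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diagram}(a)]
Only $\mu>50$ remains. There $p\ge p_{\mathrm T}>40$. We use the constant pressure ensemble for $N+1$ ordered rods at a pressure $\Pi>26$. Write the spacings as $x_{i+1}-x_i=1+|y_i|^2$ with $y_i\in\R^2$. Up to a constant factor, Lebesgue measure for the spacings becomes Lebesgue measure on $\R^{2N}$. The weight is $e^{-V}$ with
\[
 V=\Pi(x_N-x_0)-\beta\sum_{i<j}(x_j-x_i)^{-\alpha}.
\]
The function $x_j-x_i\ge j-i$ is convex in $y$, depends only on $y_i,\dots,y_{j-1}$, and has squared gradient at most $4(x_j-x_i)$. A given $y_m$ enters at most $n$ pairs with $j-i=n$. Since $\beta\le7\sigma/2$ and $\sigma\le1/4$,
\[
 \operatorname{Hess}V\ge2\Pi-4\beta\alpha(\alpha+1)\sum_{n\ge1}n^{-\alpha}\ge2\Pi-50\ge2 .
\]
The Brascamp--Lieb inequality~\cite{bl} then gives $\Var f\le\frac12\E|\nabla f|^2$, so $\Var(x_N-x_0)\le2\E|y|^2$. Integration by parts gives $2N=\E[y\cdot\nabla V]\ge2\Pi\,\E|y|^2$. Hence the Gibbs free energy per rod has a second derivative in $\Pi$ bounded by $1$, uniformly in $N$. By the equivalence of ensembles its limit is $\log z$ as a function of the pressure. This function is therefore $C^1$, with derivative at least $1$, and its inverse is $C^1$ as well.
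\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exponents}(a) and (b)]
Near the critical point and for $b\le b_c$, Theorem~\ref{thm:fixed} says that $\mu=\Psi(b,\rho)$. Both claims follow from Taylor's formula.
\end{proof}

\subsection{Below the critical temperature}

\begin{proof}[Proof of Theorems~\ref{thm:diagram}(b) and~\ref{thm:exponents}(c)]
Let $b>b_c$. By~\eqref{eq:crude} the slopes of $p$ tend to $0$ and $1$ at $\mu=\mp\infty$. So there is $\mu_*$ such that $\rho_-\le\rho_c\le\rho_+$ at $\mu_*$. By convexity, $0\le p(\mu_*)\le p(0)+\rho_c\mu_*$. Moreover $p(\mu)\ge p_{\mathrm T}(\mu)\ge\mu/2$ and $\rho_c\le2/5$. It follows that $p(\mu_*)+|\mu_*|\le Cb$. Thus~\eqref{eq:minimizer} holds at $\mu_*$ with $\eps_k\le CbK_k^{-20}$.

\smallskip
\emph{Near the critical point.} Let $t=b/b_c-1\le t_0$, where $t_0\le1/50$ is a small constant that does not depend on $K_0$. Then $b\le7$. Choose $k$ with $b_{k+1}<b\le b_k$. By~\eqref{eq:gap}, $1/K_k\le Ct$. Hence $\eps_k$ and the $C^5$ distance between $r_k$ and $r$ are both $O(t^{20})$.

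On $I$ we have $g_k'(\rho)=r_k^{-1}(\sqrt b,\rho)-b\rho$. This function is bounded in $C^5([6,b_k]\times I)$. Its Taylor coefficients at $(b_c,\rho_c)$ are those of $\Psi$, up to $O(t^{20})$. Therefore
\[
 \frac{g_k'(\rho_c+\sqrt t\,x)-g_k'(\rho_c)}{t^{3/2}}=-A_1x+A_2x^3+\sqrt t\,(B_1x^2+B_2x^4)+O(t),
\]
in $C^1$ on bounded sets of $x$. Call the left-hand side $q(x)$. Maxwell's rule consists of the equations
\[
 q(x_-)=q(x_+)=q_0,\qquad \int_{x_-}^{x_+}(q(x)-q_0)\,\dd x=0 .
\]
At $t=0$ they have the non-degenerate solution $x_\pm=\pm x_0$, $q_0=0$, with $x_0=\sqrt{A_1/A_2}$. By the inverse function theorem they have, for small $t$, a solution with
\begin{align*}
 q_0&=\sqrt t\,\bigl(\tfrac13B_1x_0^2+\tfrac15B_2x_0^4\bigr)+O(t),\\
 2A_1(x_\pm\mp x_0)&=q_0-\sqrt t\,\bigl(B_1x_0^2+B_2x_0^4\bigr)+O(t).
\end{align*}
So $g_k$ has a double tangent, of some slope $\mu^0$, which touches it at
\[
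 \rho_\pm^0=\rho_c\pm x_0\sqrt t+A_3t+O(t^{3/2}).
\]

Let $G$ be $g_k$ minus this tangent. On $I$ we have $G''''\ge24$ by (P2). The remainder formula for Hermite interpolation gives
\begin{equation}\label{eq:well}
 G(\rho)\ge(\rho-\rho_-^0)^2(\rho-\rho_+^0)^2\qquad(\rho\in I).
\end{equation}
By Rolle's theorem $G'$ has just three zeros in $I$, so $G'(\frac15)<0<G'(\frac12)$. Outside $I$ and within the range of $R_k$, the derivative $g_k'$ is increasing, by (P1) and $b\le7$. Beyond that range, convexity of $f_k$ gives $g_k'\ge H_k-ba_k\ge60>\mu^0$. Hence $G\ge c>0$ outside $I$.

Suppose that $\mu_*\ge\mu^0$; the other case is symmetric. Eq.~\eqref{eq:minimizer} with $\rho'=\rho_+^0$ reads
\[
 G(\rho_\pm)+(\mu_*-\mu^0)(\rho_+^0-\rho_\pm)\le\eps_k .
\]
For $\rho_-$ both terms are non-negative, and $\rho_+^0-\rho_-\ge c\sqrt t$. Hence $\mu_*-\mu^0\le C\eps_k/\sqrt t$, and then $G(\rho_\pm)\le C\eps_k/\sqrt t$ for both signs. Since $\rho_-\le\rho_c\le\rho_+$, it follows from~\eqref{eq:well} that $\rho_\pm=\rho_\pm^0+O(t^9)$. This proves~\eqref{eq:intro-curve}. It also proves $\rho_-<\rho_c<\rho_+$ if $t_0$ is small enough.

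\smallskip
\emph{Away from the critical point.} Let $t>t_0$. For large $K_0$ there is $\delta>0$, depending only on $t_0$, such that $g_{\mathrm W}''\le-cb$ on $[\rho_c-\delta,\rho_c+\delta]$. By~\eqref{eq:crude}, $|g_0-g_{\mathrm W}|\le Cb(1-a_0)$. For large $K_0$ and small $\sigma$ we therefore have
\[
 g_0(\rho_c)-\tfrac12\bigl(g_0(\rho_c-\delta)+g_0(\rho_c+\delta)\bigr)\ge cb\delta^2-Cb(1-a_0)>\eps_0 .
\]
So~\eqref{eq:minimizer} fails for $\rho=\rho_c$ and $k=0$. Again $\rho_-<\rho_c<\rho_+$.

\smallskip
The strict inequalities make $\mu_*$ unique. At $b=b_c$ the only chemical potential with density $\rho_c$ is $\mu_c$. Finally, $\mu_*$ is locally bounded, and the set of $(\beta,\mu)$ with $\rho_-\le\rho_c\le\rho_+$ is closed, because $p$ is continuous and convex in $\mu$. Hence $\mu_*$ is continuous and tends to $\mu_c$ as $\beta\searrow\beta_c$.
\end{proof}

The limits in Theorem~\ref{thm:exponents} follow by letting $K_0\to\infty$ slowly as $\sigma\to0$. For the pressure, \eqref{eq:crude} and~\eqref{eq:minimizer} give $p(\beta_c,\mu_c)=\sup_\rho(\mu_c\rho-g_{\mathrm W}(\rho))+o(1)$. This tends to the value $1/8$ of $\rho/(1-\rho)-b\rho^2/2$ at $\rho=1/3$, $b=27/4$.

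\end{document}
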